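\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{bm, amssymb, amsmath, amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ba}{\bm{a}}
\newcommand{\be}{\bm{e}}
\newcommand{\bff}{\bm{f}}
\newcommand{\bs}{\bm{s}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bth}{\bm{\theta}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bD}{\bm{D}}
\newcommand{\bH}{\bm{H}}
\newcommand{\bI}{\bm{I}}
\newcommand{\bS}{\bm{\Sigma}}
\newcommand{\bV}{\bm{V}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bOm}{\bm{\Omega}}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\snr}{snr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Efficient Estimation in Linear Time for\\ Gaussian Process Models with Noise}
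\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Measurement noise weakens the screening effect on which many scalable Gaussian
likelihoods rely. We show that for Mat\'ern processes the Fisher information is
nevertheless local, whatever the sampling sites and the noise level. If data in
$\R^d$ are cut into $J$ blocks along a randomly shifted dyadic grid, the
blockwise restricted score differs from the exact score by a variance of order
$J+J^{1/d}N^{1-1/d}$, where $N$ is the effective number of degrees of freedom.
Logarithmic factors enter only when $d=1$ or the smoothness is estimated, and
the order is sharp for $d\ge2$. From this bound we build estimating equations
that are exactly unbiased and have linear cost. On a bounded domain they give an
asymptotically efficient estimator of the scale, smoothness and nugget, with
valid standard errors, in $O(n)$ operations and $o(n)$ covariance evaluations.
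This holds for every sequence of designs along which the information grows like
some power of $n$, including clustered, replicated and track designs.
\end{abstract}

\section{Introduction} \label{sec:intro}

Spatial measurements are commonly described by the model
\begin{equation} \label{eq:model}
  Y(\bx)=Z(\bx)+\varepsilon(\bx),
\end{equation}
in which $Z$ is a mean-zero Gaussian process and $\varepsilon$ is independent
Gaussian noise of variance $\eta^2$. Data at sites $\bx_1,\dots,\bx_n\in\R^d$
then form a vector $\by=\bz+\bm{\varepsilon}$ with covariance matrix
$\bV=\bS+\eta^2\bI$. Sites may be repeated, with independent errors. We take
$Z$ to have the Mat\'ern covariance function
\[
  K(\bx)=(2\pi)^{-d}\int e^{i\omega\cdot\bx}\,
  \phi\,(\kappa^2+|\omega|^2)^{-\nu-d/2}\dif\omega,
\]
with scale $\phi$, smoothness $\nu$ and inverse range $\kappa$.

Direct evaluation of the likelihood takes $O(n^3)$ operations. Vecchia's
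approximation \cite{vecchia} conditions each observation on a few neighbors. Its
cost is linear in $n$, and its score gives unbiased estimating equations
\cite{scw}. Its accuracy, however, rests on the screening effect
\cite{stein2011}, which noise damages \cite{kg}. As the sites become denser, any
fixed number of neighbors differ from one another mostly by noise, and the
variation of $Z$ shows only in averages of more and more observations. If the
sites are irregular, the amount of averaging needed also changes from place to
place.

Geoga and Stein \cite{gs} respond by approximating $\bS^{-1}$ alone and fitting
the resulting model with the EM algorithm. Their aim is to recover accuracy
while keeping linear cost and unbiasedness, and they leave the statistical
efficiency and the standard errors of the estimator open. Unbiasedness in fact
fails for that approximation, as we show in Section \ref{sec:bias}. The question
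behind their work therefore remains: with noisy data, can one method have linear
cost, unbiased estimating equations and the efficiency of maximum likelihood?

In this work we show that it can. Theorem \ref{thm:area} bounds what is lost by
cutting the data into independent blocks, with no condition on the sites or the
noise level. Theorem \ref{thm:uee} compresses each block to a bounded number of
summaries and removes the resulting bias exactly, using two randomly chosen
sites from each small cell. Theorem \ref{thm:eff} turns these equations into an
asymptotically efficient estimator. Its total cost, including the search for a
starting value, is $O(n)$.

\subsection{Comparison with existing methods} \label{sec:comparison}

The strongest guarantee that we know for a scalable spatial likelihood is that
of Kang, Sch\"afer, Guinness and Katzfuss \cite{kang}, which builds on
\cite{sko}. They show that Vecchia's approximation with order $\log^d n$
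neighbors inherits the asymptotics of maximum likelihood. They assume noiseless
data, quasi-uniform sites, a spectral density that is the reciprocal of a
polynomial, and a process conditioned to vanish outside the domain. The
treatments of noise in \cite{gs,kg,sko} have no efficiency guarantee. Unbiased
estimating equations are developed in \cite{sca,sunstein}. The efficiency bound
in \cite{sca} depends on a condition number, and the method requires solves with
the full covariance matrix. Independent blocks are studied in
\cite{caragea,stein2014}, and local contrasts in \cite{castrillon,keshavarz}.

If cost is ignored, more is known. Tang, Zhang and Banerjee \cite{tang} treat
maximum likelihood with a nugget and known smoothness, and Simas and Wallin
\cite{simas} treat unknown smoothness for noiseless data on grids. Castruccio
\cite{castruccio} proves that exact maximum likelihood is efficient under noise
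for a wider class of spectral densities than ours. When the smoothness is
unknown, that result requires designs without large gaps. Theorem
\ref{thm:eff} has no such requirement, so even its statistical content appears
to be new for data on tracks or fractals. Quadratic variations give inexpensive
consistent estimators under noise \cite{lohsun}, but they are not known to be
efficient. For equally spaced data on a line, local averaging and blocking are
known to give optimal rates or efficiency \cite{gloter,reiss,szymanski}, and our
construction extends those ideas to scattered sites.

Three tools in the proofs are borrowed: finite range decomposition
\cite{bauerschmidt}, randomly shifted dyadic grids \cite{arora}, and adaptive
piecewise polynomial approximation \cite{birman}.

\section{Estimating covariance parameters using local contrasts} \label{sec:method}

Let $\bth=(\log\phi,\nu,\log\eta^2,\log\kappa)$ range over a compact box
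$\Theta$ on which $0<\nu_-\le\nu\le\nu_+$. Positive constants $c,C$ depend only
on $d$ and $\Theta$ unless we say otherwise. A dot denotes the derivative in a
direction $v=(v_\phi,v_\nu,v_\eta,v_\kappa)$. The exact score in that direction
is
\begin{equation} \label{eq:score}
  s_v=v^T\bs=\tfrac12\{\by^T\bA\by-\tr(\bA\bV)\},\qquad
  \bA=\bV^{-1}\dot{\bV}\bV^{-1},
\end{equation}
and $\FI=\Var(\bs)$ is the Fisher information. The effective number of degrees
of freedom is $N=\tr(\bS\bV^{-1})$. For comparison, the information about
$\log\phi$ is $\frac12\tr\{(\bS\bV^{-1})^2\}\le N/2$.

Suppose that the sites lie in $[0,\ell_0)^d$, where $\ell_0\ge1$ is any power of
two, and draw $U$ uniformly from that cube. The \emph{root} is
$[0,2\ell_0)^d-U$, and its half-open dyadic subcubes are the \emph{grid cubes}.
We write $\ell(Q)$ for the side of a cube and $n(Q)$ for the number of sites in
it. A \emph{selection} $\cQ$ is a finite set of grid cubes that includes the
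root. Assigning each site to the smallest selected cube that contains it divides
the data into blocks $B$, one for each cube $Q_B\in\cQ$.

Put $q=\lceil\nu_+\rceil+d+1$, and let $\mathcal P$ be the space of polynomials
of degree less than $q$, with dimension $q_0$. A \emph{contrast} is a vector
$\ba$ with $\sum_ia_ig(\bx_i)=0$ for all $g\in\mathcal P$. Let the columns of
$\bW_B$ be a basis for the contrasts supported on $B$, and set
\begin{equation} \label{eq:block}
  \bOm_B=\bW_B(\bW_B^T\bV\bW_B)^{-1}\bW_B^T,\qquad
  \bA_{\cQ}=\sum_B\bOm_B\dot{\bV}\bOm_B,
\end{equation}
with $\bOm_B=\bm0$ if there is no nonzero contrast. Using $\bA_{\cQ}$ for $\bA$
in (\ref{eq:score}) gives $s_v^{\cQ}$, the sum of the restricted likelihood
scores of the blocks.

\begin{theorem} \label{thm:area}
For all sites, all $\eta>0$, all $J\ge1$ and all $|v|\le1$,
\[
  \E_U\sup_{|\cQ|\le J}\Var(s_v^{\cQ}-s_v)\le
  C\bigl\{1+|v_\nu|\log(2+n/\eta^2)\bigr\}^2\times
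  \begin{cases}
    J+J^{1/d}N^{1-1/d}, & d\ge2,\\
    J\log(2+N/J), & d=1,
  \end{cases}
\]
where the variance is over $\by$ and $C$ does not depend on $\eta$.
\end{theorem}

Relative to $N$, the main term is $(J/N)^{1/d}$. This is the ratio of surface to
volume for a cube holding $N/J$ degrees of freedom, although the sites need not
fill any volume. Because the supremum is inside the expectation, the cubes may
be chosen after the shift is drawn.

All proofs are in Appendix \ref{sec:proofs}. The idea for Theorem
\ref{thm:area} is to write $Z$ as a superposition of independent bumps of all
widths. Each bump has a leverage, and the leverages add up to order $N$. The
error in the score is controlled by the leverage of the bumps that cross a block
boundary. Few of these bumps are wide, and the random shift is unlikely to cut
any given narrow one.

\subsection{Compression and stochastic trace estimation} \label{sec:compress}

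With noise, a block with few degrees of freedom may still contain a great many
observations. To compress it, we use the local signal-to-noise ratio
\[
  \snr(Q)=n(Q)\,\ell(Q)^{2\nu},
\]
and we call a cube \emph{resolved} if $\ell(Q)\le1$ and $\snr(Q)\ge1$. Given a
working smoothness $\nu_0\in[\nu_-,\nu_+]$, used in place of $\nu$, and an
integer $L\ge2$, we construct three partitions.
\begin{enumerate}
\item The \emph{leaves} are the maximal grid cubes with $0<\snr(Q)<1$.
\item To form \emph{blocks}, visit the ancestors of the leaves from small to
large. Select a cube if it contains at least $L^d$ leaves that lie in no cube
selected so far, and finally select the root. Each block consists of at most
$(2L)^d$ leaves.
\item To form \emph{cells}, split each leaf into $2^{kd}$ congruent cubes, where
$k$ is the least integer with $2^{\nu_0k}\ge L^d$.
\end{enumerate}
These partitions are held fixed as $\bth$ varies. Place in every cell a scaled
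copy of one fixed set of $q_0$ nodes that is unisolvent for $\mathcal P$.
Interpolate $Z$ at these nodes, cell by cell, and let $\tilde{\bz}$ be the
values of the interpolant at the sites. Put $\tilde{\bS}=\Var(\tilde{\bz})$ and
$\tilde{\bV}=\tilde{\bS}+\eta^2\bI$, and define $\tilde{\bA}$ by using
$\tilde{\bV}$ for $\bV$ throughout (\ref{eq:block}).

The form $\by^T\tilde{\bA}\by$ is cheap, but its exact mean
$\tr(\tilde{\bA}\bV)$ involves all pairs of sites in each block. We estimate
this mean without bias. Choose one site uniformly from each nonempty cell,
independently across cells. Let $\bD$ be the diagonal matrix whose entry at a
chosen site is the number of sites in its cell, and whose other entries are
zero. Then $\E\bD=\bI$. With two independent copies $\bD_1,\bD_2$, set
\begin{equation} \label{eq:psi}
\begin{split}
  \hat{\bS}&=\Cov\bigl\{\tilde{\bz}+\bD_1(\bz-\tilde{\bz}),\
  \tilde{\bz}+\bD_2(\bz-\tilde{\bz})\bigm|\bD_1,\bD_2\bigr\},\qquad
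  \hat{\bV}=\hat{\bS}+\eta^2\bI,\\
  \psi_v&=v^T\bm\psi=\tfrac12\{\by^T\tilde{\bA}\by-\tr(\tilde{\bA}\hat{\bV})\}.
\end{split}
\end{equation}
As with the stochastic traces of \cite{gs,sca}, expectations include the
auxiliary randomness, which here is $(U,\bD_1,\bD_2)$. The Godambe information
of $\bm\psi$ is
$\mathcal G=(\E\nabla\bm\psi)^T\Var(\bm\psi)^{-}(\E\nabla\bm\psi)$, with a
generalized inverse if needed.

Let $m_j$ be the number of resolved cubes of side $2^{-j}$ in the standard,
unshifted dyadic grid. For a reference length $h>0$, define
\[
  w(t)=1+|\log(t/h)|,\qquad M_h=\sum_{j\ge0}w(2^{-j})^4m_j,\qquad
  |v|_h=|v_\phi+2v_\nu\log h|+|v_\nu|+|v_\eta|+|v_\kappa|.
\]
The first term of $|v|_h$ measures the change in the variation of $Z$ at length
$h$. We call a design in $[0,1)^d$ \emph{regular} if, for some level $j_*$ and
some $C_*\ge1$,
\begin{equation} \label{eq:regular}
  m_j\le C_*2^{-|j-j_*|/C_*}m_{j_*}\qquad\text{for all }j\ge0.
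\end{equation}

\begin{theorem} \label{thm:uee}
The following hold for all sites and all $\bth\in\Theta$.
\begin{enumerate}
\item For every $\nu_0$ and $L$, we have $\E_{\bth}\bm\psi(\bth)=\bm0$.
\item Given the partitions and one $O(n)$ pass through the data, each evaluation
of $\bm\psi$ takes at most $CL^C$ operations and covariance evaluations per
leaf. There are at most $n$ leaves, and at most $Cn^{d/(2\nu_0+d)}$ if the sites
lie in $[0,1)^d$.
\item If $\nu_0=\nu$ and $L\ge C$, then for all $v$ and $h$,
\[
  \E(\psi_v-s_v)^2\le CL^{-1/3}\bigl\{(M_h+L^d)|v|_h^2+v^T\FI v\bigr\}.
\]
\item Suppose that $\nu_0=\nu$, that $\kappa$ is known, and that the design is
regular with $m_{j_*}\ge L^d$. Then
\[
  \mathcal G\succeq(1-CL^{-1/3})\,\FI,
\]
where $C$ depends also on $C_*$, but not on $n$.
\end{enumerate}
\end{theorem}

On regular designs, therefore, any efficiency below one is reached with a number
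of summaries per block that does not grow with $n$.

\subsection{Asymptotic efficiency for arbitrary designs} \label{sec:efficient}

On a bounded domain the number of leaves is at most a fractional power of $n$.
We can therefore let $L$ grow at no cost in the order of the running time, and
this removes the need for (\ref{eq:regular}). In this subsection $\bth$, $\bs$
and $\FI$ refer to the three parameters $(\log\phi,\nu,\log\eta^2)$, and the
algorithm holds $\kappa$ at a fixed working value in its range. It uses small
constants $c_0,c_1>0$.
\begin{enumerate}
\item Compute the pilot estimate $\tilde{\bth}$ of Lemma \ref{lem:pilot}, which
compares the mean squares of contrasts at two scales.
\item Build the partitions with $\nu_0=\tilde\nu$ and $L=\lceil n^{c_1}\rceil$.
Let $\bm\Psi(\bth')$ be (\ref{eq:psi}) with $\tilde{\bA}$ evaluated at
$\tilde{\bth}$ and $\hat{\bV}$ evaluated at $\bth'$. Let $\hat{\FI}$ be the
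symmetric part of $-\nabla\bm\Psi(\tilde{\bth})$.
\item Starting from $\tilde{\bth}$, repeat $\lceil\log n\rceil$ times: replace
$\bth'$ by the point closest to $\bth'+\hat{\FI}^{-1}\bm\Psi(\bth')$, in the
norm defined by $\hat{\FI}$, in the box of half-width $2n^{-c_0}$ about
$\tilde{\bth}$. Call the result $\hat{\bth}$. If $\hat{\FI}$ is not positive
definite, return $\tilde{\bth}$.
\end{enumerate}
We count real arithmetic, rounding, random draws, operations on $O(\log n)$-bit
words, and evaluations of $K$ or its parameter derivatives at unit cost.

\begin{theorem} \label{thm:eff}
For each $n$, let $n$ arbitrary sites in $[0,1)^d$ be given. Suppose that, for
some $\gamma>0$ and all large $n$,
\begin{equation} \label{eq:growth}
  \sum_jm_j\ge n^\gamma\qquad\text{when the $m_j$ are computed with }\nu=\nu_+.
\end{equation}
Let the true $\bth$ be interior to its box, and suppose either that the working
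value of $\kappa$ is correct or that $d\le3$. For suitable $c_0,c_1$ depending
only on $(d,\Theta,\gamma)$, the following hold, with $\bs$ and $\FI$ computed
under the true model.
\begin{enumerate}
\item The algorithm takes $O(n)$ operations, of which $O(n^{1-c})$ are
covariance evaluations.
\item The model is locally asymptotically normal: for fixed $u\in\R^3$, the
log-likelihood ratio of $\bth+\FI^{-1/2}u$ to $\bth$ is
$u^T\FI^{-1/2}\bs-\frac12|u|^2+o_P(1)$, and
$\FI^{-1/2}\bs\Rightarrow\mathcal N(\bm0,\bI)$.
\item The estimator is asymptotically efficient and $\hat{\FI}$ gives valid
standard errors:
\[
  \FI^{1/2}(\hat{\bth}-\bth)=\FI^{-1/2}\bs+o_P(1),\qquad
  \FI^{-1/2}\hat{\FI}\,\FI^{-1/2}=\bI+o_P(1).
\]
\end{enumerate}
\end{theorem}

Efficiency has its usual meaning under local asymptotic normality
\cite[Chapter 8]{vdv}. Condition (\ref{eq:growth}) asks only that the data be
informative. Lemma \ref{lem:count} gives $N\le C(\log n)^4\sum_jm_j$, so the
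condition holds whenever the information about $\log\phi$ grows like some
positive power of $n$ throughout $\Theta$. For $d\le3$ the range cannot be
estimated consistently \cite{zhang}, and the theorem says that not knowing it
costs nothing.

\section{Demonstrations} \label{sec:demo}

The examples in this section are analytic. We report no numerical experiments.

\subsection{Sampling designs} \label{sec:designs}

Every design in $[0,1)^d$ satisfies
\begin{equation} \label{eq:mj}
  m_j\le\min(2^{jd},\,n2^{-2\nu j}),\qquad\text{and hence}\qquad
  \sum_jm_j\le Cn^{d/(2\nu+d)}.
\end{equation}
Suppose that a fixed fraction of the sites is drawn independently from a density
bounded below on some ball, and that the rest are placed anywhere. Take
$2^{j_*}$ to be a small multiple of $n^{1/(2\nu+d)}$. By Chernoff's inequality,
almost surely for large $n$, all cubes of that level inside the ball are
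resolved, and (\ref{eq:mj}) shows that the design is regular. For sites drawn
uniformly along finitely many smooth arcs, the same argument applies with $1$ in
place of $d$.

Condition (\ref{eq:growth}) is much weaker. Let the sites be drawn independently
from any distribution that gives each cube mass $O(\ell(Q)^{d_0})$ for some
$d_0>0$, and take a dyadic side $\ell\asymp n^{-1/(4\nu_++2d)}$. The cubes of
mass at least $\ell^d/2$ carry at least half of the mass, so their number is at
least of order $\ell^{-d_0}$. Almost surely they are all resolved for large $n$,
and Theorem \ref{thm:eff} applies.

Claim 3 of Theorem \ref{thm:uee} also covers increasing domains. If the sites
have a fixed minimum separation, then $M_1=O(n)$. Under the customary assumption
that $\FI/n$ is bounded below, the relative loss of information is then
$O(L^{-1/3})$ for all four parameters once $n\ge L^d$.

\subsection{Sharpness of the bound for blocks} \label{sec:sharp}

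Let $d\ge2$, fix $\bth$, and let the sites be a cube of $n$ points in
$\mathbb Z^d$. Then $\bV\preceq C\bI$ and $N\asymp n$. Select the root and all
occupied grid cubes of side $r$, where $C\le r\le n^{1/d}/4$, so that
$J\asymp n/r^d$. For $v=(1,0,1,0)$ we have $\dot{\bV}=\bV$, and identity
(\ref{eq:XP}) below gives
\[
  2\Var(s_v^{\cQ}-s_v)\ge\sum_{B\ne B'}\tr(\bOm_B\bV\bOm_{B'}\bV).
\]
Along a coordinate axis, the ratio of consecutive values of $K$ tends to
$e^{-\kappa}$. Hence two $q$th differences along that axis have nonzero
covariance at some fixed lag at which their supports are disjoint. Two adjacent
full blocks contain $r^{d-1}$ such pairs, one on each lattice line through their
common face. The differences $\ba$ in $B$ have disjoint supports, so
$\sum\ba\ba^T\preceq C\bOm_B$, and the trace for this pair of blocks is at least
$cr^{d-1}$. The variance is thus at least of order
$n/r\asymp J^{1/d}N^{1-1/d}$, which matches Theorem \ref{thm:area}.

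\subsection{A comparison with the latent Vecchia likelihood} \label{sec:bias}

Claim 2 of Theorem 1 in the arXiv version of \cite{gs} states that the score of
a Vecchia approximation stays unbiased when noise is added to the approximate
covariance. The following example shows that a correction such as the one in
(\ref{eq:psi}) is needed. Take three sites on an equilateral triangle, with
variance $\sigma^2$ and all correlations equal to $1/2$. Conditioning each site
on its predecessor gives a matrix $\bS_1$ that differs from $\bS$ only in that
the $(1,3)$ correlation is $1/4$. Put $\bV_1=\bS_1+\bI$. At
$\sigma^2=\eta^2=1$,
\[
  \E\,\partial_{\sigma^2}\bigl\{\log|\bV_1|+\by^T\bV_1^{-1}\by\bigr\}
  =-\tr\bigl\{\bV_1^{-1}\bS_1\bV_1^{-1}(\bS-\bS_1)\bigr\}=\frac{41}{6272}\ne0.
\]
The example does not affect the EM iteration of \cite{gs} as a way to maximize
that approximate likelihood.

\section{Discussion} \label{sec:discussion}

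Noise forces a good predictor to use many observations, but it leaves the
information about the covariance parameters local. The right measure of the size
of a neighborhood is its effective number of degrees of freedom. In this sense
noise makes the problem smaller: on a bounded domain, all the work after sorting
and summarizing the data is sublinear in $n$.

Several questions remain. We have not optimized the exponent $1/3$ or the
polynomial degree $q$, and the constants in our proofs are large, so a practical
version will need smaller choices and numerical study. The function $\bm\psi$
need not be the gradient of an objective. Our error bounds are small compared
with $N$, so they do not give efficiency for a parameter with much less
information, such as the range when the domain grows slowly while the sites
become dense. Finally, Theorem \ref{thm:area} uses the Mat\'ern form only
through Lemma \ref{lem:bumps}. We expect it to extend to anisotropic and
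smoothly nonstationary models, but separable and analytic covariances would need
different ideas.

\appendix

\section{Proofs} \label{sec:proofs}

Distances between points of $\R^d$ are in the maximum norm. We write
$\|\cdot\|$ for Hilbert space and operator norms, and $\|\cdot\|_F$ for the
Frobenius (Hilbert--Schmidt) norm. For symmetric $\bm S$ put
$\|\bm S\|_V=\|\bV^{1/2}\bm S\bV^{1/2}\|_F$, so that
$\Var(\frac12\by^T\bm S\by)=\frac12\|\bm S\|_V^2$. For a function $g$, the
vector of its values at the sites is $\bm g$.

\subsection{The loss from independent blocks}

We index bumps by $\xi=(u,t)\in\R^d\times(0,\infty)$, with the measure
$\dif\mu=t^{-d-1}\dif u\dif t$, and put $\alpha(t)=\min(t^\nu,t^{-d-2})$. No
constant in this subsection depends on $\eta$.

\begin{lemma} \label{lem:bumps}
There are functions $f_\xi$ and $f^\circ_\xi=\partial f_\xi/\partial\log\kappa$
that vanish beyond distance $t$ from $u$, have spatial derivatives of order
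$j\le q$ bounded by $C\alpha(t)t^{-j}$, and satisfy the following.
\begin{itemize}
\item[(a)] $K(\bx-\bx')=\int f_\xi(\bx)f_\xi(\bx')\dif\mu$ and
$\int\bff^\circ_\xi\bff^{\circ T}_\xi\dif\mu\preceq C\bS$. The function $f_\xi$
depends on $(\phi,\nu)$ only through a factor $\{\phi/c(\nu)\}^{1/2}t^\nu$, with
$c(\nu)$ smooth and positive. In particular, $\dot f_\xi$ is a combination of
$f_\xi$ and $f^\circ_\xi$ with coefficients bounded by $C|v|_t$.
\item[(b)] If $g$ is supported in a cube of side $3\ell$ and its derivatives of
order $j\le q$ are bounded by $\ell^{-j}$, then
$(\ba^T\bm g)^2\le C(\ell^d+\ell^{-2\nu})\,\ba^T\bS\ba$ for all $\ba$.
\item[(c)] If $\ba$ is a contrast supported in a cube of side $\ell\le t$, then
$|\ba^T\bff_\xi|+|\ba^T\bff^\circ_\xi|\le C(\ell/t)^{d+1}(\ba^T\bS\ba)^{1/2}$.
\item[(d)] The leverage
$p(\xi)=\bff_\xi^T\bV^{-1}\bff_\xi+\bff_\xi^{\circ T}\bV^{-1}\bff^\circ_\xi$
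satisfies
\[
  N\le\int p\dif\mu\le CN,\qquad
  p(\xi)\le C\min\{1,\ t^{-d-4},\ \alpha(t)^2n(\xi)/\eta^2\},
\]
where $n(\xi)$ is the number of sites within distance $t$ of $u$.
\end{itemize}
\end{lemma}

\begin{proof}
The construction is of the type in \cite{bauerschmidt}. Let $\Phi$ be the
Fourier transform of a nonzero, real, even, smooth function supported in
$[-1,1]$. Let $\chi_r$ be the inverse Fourier transform of
$\omega\mapsto\Phi(\sqrt{r^2+\omega\cdot\omega})$. This function of $\omega$ is
entire, and it is bounded by $Ce^{|\mathrm{Im}\,\omega|}$ because
$|\mathrm{Im}\sqrt{r^2+\omega\cdot\omega}|\le|\mathrm{Im}\,\omega|$. By the
Paley--Wiener theorem, $\chi_r$ is supported in the unit ball. The same function
is Schwartz in $(r,\omega)\in\R^{d+1}$, so all spatial derivatives of $\chi_r$
and $r\partial_r\chi_r$ are bounded and decay faster than any power of $r$.
Define
\[
  f_\xi(\bx)=\{\phi/c(\nu)\}^{1/2}\,t^\nu\chi_{\kappa t}\{(\bx-u)/t\},\qquad
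  c(\nu)=\int_0^\infty r^{2\nu+d-1}\Phi(r)^2\dif r.
\]
The support and derivative bounds follow. With
$\rho=(\kappa^2+|\omega|^2)^{1/2}$, the kernel
$\int f_\xi(\bx)f_\xi(\bx')\dif\mu$ has spectral density
\[
  \frac{\phi}{c(\nu)}\int_0^\infty t^{2\nu+d-1}\Phi(t\rho)^2\dif t
  =\phi\rho^{-2\nu-d}.
\]
For $f^\circ_\xi$, the factor $\Phi(t\rho)$ is replaced by
$t\kappa^2\rho^{-1}\Phi'(t\rho)$, which is at most $|t\rho\,\Phi'(t\rho)|$ in
size. This gives (a).

For (b), the Cauchy--Schwarz inequality in the frequency domain bounds
$(\ba^T\bm g)^2$ by $C\,\ba^T\bS\ba\int|\hat g|^2\rho^{2\nu+d}\dif\omega$. Since
$q\ge\nu+d/2$, rescaling bounds the integral by $C(\ell^d+\ell^{-2\nu})$.

For (c), subtract from $f_\xi$ its Taylor polynomial of degree $q-1$ at the
center of the cube, and multiply by a smooth cutoff equal to one on the cube.
This does not change $\ba^T\bff_\xi$. Now (b) gives the bound with factor
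$C\alpha(t)(\ell/t)^q(\ell^{d/2}+\ell^{-\nu})\le C(\ell/t)^{q-\nu}$, and
$q-\nu\ge d+1$. The same argument applies to $f_\xi^\circ$.

The first part of (d) follows from (a). The second follows from (b) with
$\ell=t$, from $\bV\succeq\eta^2\bI$, and from
$\bm g^T\bV^{-1}\bm g=\sup_{\ba}(\ba^T\bm g)^2/\ba^T\bV\ba$.
\end{proof}

\begin{lemma} \label{lem:bessel}
For every shift and selection, and any contrasts $\ba_B$ supported on the
respective blocks, the sum $\ba=\sum_B\ba_B$ satisfies
$\ba^T\bV\ba\le C\sum_B\ba_B^T\bV\ba_B$.
\end{lemma}

\begin{proof}
The noise terms add exactly, so it suffices to bound
$\int(\sum_B\ba_B^T\bff_\xi)^2\dif\mu$. Write $\ell_B=\ell(Q_B)$, and split the
sum according to whether $\ell_B\ge t$.

Let $\ell$ be the least power of two with $\ell\ge t$. The support of $f_\xi$
meets at most $3^d$ grid cubes of side $\ell$. If a site in one such cube $Q$
belongs to a block with $\ell_B\ge t$, then $Q_B$ is the smallest selected cube
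containing $Q$. So at most $3^d$ terms with $\ell_B\ge t$ are nonzero, and these
terms contribute at most $C\sum_B\ba_B^T\bS\ba_B$.

A term with $\ell_B<t$ vanishes unless $Q_B$ is within distance $t$ of $u$. The
sum of $(\ell(Q)/t)^{d+1}$ over all grid cubes of side less than $t$ within that
distance is at most $C$. By Lemma \ref{lem:bumps}(c) and the Cauchy--Schwarz
inequality, the square of the sum of these terms is at most
\[
  C\sum_B\ba_B^T\bS\ba_B\,(\ell_B/t)^{d+1}\,
  \mathbf 1\{t>\ell_B,\ \mathrm{dist}(u,Q_B)\le t\}.
\]
For each $B$, the factor multiplying $\ba_B^T\bS\ba_B$ has $\mu$-integral at
most $C$.
\end{proof}

Let $\mathcal H=L^2(\mu)\oplus\R^n$, and define $F,G:\R^n\to\mathcal H$ by
\[
  F\ba=(\xi\mapsto\ba^T\bff_\xi,\ \eta\ba),\qquad
  G\ba=(\xi\mapsto\ba^T\dot{\bff}_\xi,\ \tfrac12v_\eta\eta\ba).
\]
Then $F^*F=\bV$, $F^*G+G^*F=\dot{\bV}$ and $\|\bm S\|_V=\|F\bm SF^*\|_F$. The
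operators $P=F\bV^{-1}F^*$ and $P_B=F\bOm_BF^*$ are orthogonal projections, with
$P_B\preceq P$. Lemma \ref{lem:bessel} says that the summation map from
$\bigoplus_B\mathrm{ran}\,P_B$ to $\mathcal H$ is bounded. Therefore, for any
bounded operators $S_{BB'}$,
\begin{equation} \label{eq:bessel}
  X:=\sum_BP_B\preceq CP,\qquad \sum_B\bOm_B\preceq C\bV^{-1},\qquad
  \Bigl\|\sum_{B,B'}P_BS_{BB'}P_{B'}\Bigr\|_F^2\le
  C\sum_{B,B'}\|P_BS_{BB'}P_{B'}\|_F^2.
\end{equation}
Define $p_B$ as we defined $p$, with $\bOm_B$ in place of $\bV^{-1}$. Then
$\sum_Bp_B\le Cp$. Let $\lambda(L)=L^{d-1}$ if $d\ge2$ and
$\lambda(L)=1+\log L$ if $d=1$.

\begin{lemma} \label{lem:main}
For each real $L\ge2$ there is a function $\Xi_L\ge0$ of the shift, with
$\E_U\Xi_L\le CN/L$, such that for every selection and every
$\Lambda\ge|v_\eta|$,
\[
  \|\bA-\bA_{\cQ}\|_V^2\le C\Lambda^2\{|\cQ|\lambda(L)+\Xi_L\}
  +C\int_{|v|_t>\Lambda}|v|_t^2\,p\dif\mu.
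\]
\end{lemma}

\begin{proof}
\emph{Bumps that cross a boundary.} Let $\mathcal U_B$ be the set of $(u,t)$ for
which $Q_B$ is the smallest selected cube of side at least $t$ that contains
$u$. These sets are disjoint. We first show that
\begin{equation} \label{eq:leak}
  b:=\sum_B\int_{\xi\notin\mathcal U_B}p_B\dif\mu\le
  C\{|\cQ|\lambda(L)+\Xi_L\}.
\end{equation}
For $t>\ell_B$, Lemma \ref{lem:bumps}(c) gives $p_B\le C(\ell_B/t)^{2d+2}$, and
$p_B=0$ unless $\mathrm{dist}(u,Q_B)\le t$. This range contributes at most $C$
per block.

Now suppose that $t\le\ell_B$, $\xi\notin\mathcal U_B$ and $p_B(\xi)>0$. Some
site $\bx$ of $B$ is within $t$ of $u$. Since $\xi\notin\mathcal U_B$, some
selected cube $Q$ of side at least $t$ contains exactly one of $\bx$ and $u$.
Hence $u$ is within $t$ of $\partial Q$. As $\sum_Bp_B\le Cp$, it suffices to
integrate $p$ over the set of such $\xi$. For a given $Q$, those with
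$\ell(Q)/L\le t\le\ell(Q)$ have measure at most
\[
  C\int_{\ell(Q)/L}^{\ell(Q)}\ell(Q)^{d-1}t^{-d}\dif t\le C\lambda(L),
\]
and $p\le C$. For the others, $Lt<\ell(Q)\le2\ell_0$. Let $\tau$ be the largest
power of two not exceeding $Lt$, so that $\tau\le\ell_0$. Then $\partial Q$ lies
in the hyperplanes $\{x_j\in\tau\mathbb Z-U_j\}$, $j\le d$. For fixed $\xi$, the
event that $u$ is within $t$ of one of these hyperplanes does not involve $\cQ$
and has probability at most $2dt/\tau\le4d/L$. Let $\Xi_L$ be the integral of
$p$ over the $\xi$ with $Lt<2\ell_0$ for which this event occurs. Then
$\E_U\Xi_L\le CN/L$, and (\ref{eq:leak}) holds.

\emph{Reduction to a bounded operator.} Put $T=G\bV^{-1}F^*$ and
$\mathcal D(T)=PTP-\sum_BP_BTP_B$. Since $TP=T$ and $TP_B=G\bOm_BF^*$,
\[
  F(\bA-\bA_{\cQ})F^*=\mathcal D(T)+\mathcal D(T)^*.
\]
Let $T_2$ be $T$ followed by restriction to $\{\xi:|v|_t>\Lambda\}$, and let
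$T_1=T-T_2$. By (\ref{eq:bessel}) and Lemma \ref{lem:bumps}(a),
\[
  \|\mathcal D(T_2)\|_F^2\le C\|T_2\|_F^2\le
  C\int_{|v|_t>\Lambda}|v|_t^2\,p\dif\mu,\qquad \|T_1\|\le C\Lambda.
\]

\emph{Interactions between blocks.} Let $\Pi_B$ be the projection of
$\mathcal H$ onto $L^2(\mathcal U_B)$ together with the noise coordinates of
$B$. These projections are mutually orthogonal. The noise components of $P_B$
and $T_1P_B$ lie in the coordinates of $B$, so
\[
  \sum_B\|(1-\Pi_B)P_B\|_F^2\le b,\qquad
  \sum_B\|(1-\Pi_B)T_1P_B\|_F^2\le C\Lambda^2b.
\]
Write $P_BT_1P_{B'}=P_B(1-\Pi_{B'})T_1P_{B'}+P_B\Pi_{B'}T_1P_{B'}$. Sum the
squared norm of the first term over $B$ using $X\preceq CP$, and that of the
second over $B'\ne B$ using orthogonality. This gives
\[
  \sum_{B\ne B'}\|P_BT_1P_{B'}\|_F^2\le
  C\sum_{B'}\|(1-\Pi_{B'})T_1P_{B'}\|_F^2
  +2\|T_1\|^2\sum_B\|P_B(1-\Pi_B)\|_F^2\le C\Lambda^2b.
\]
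The same argument applies with the identity in place of $T_1$. Since the
contrasts on each block have codimension at most $q_0$, it yields
\begin{equation} \label{eq:XP}
  \|X-P\|_F^2=\sum_{B\ne B'}\|P_BP_{B'}\|_F^2+(n-\tr X)\le Cb+q_0|\cQ|.
\end{equation}
Finally,
\[
  \mathcal D(T_1)=(P-X)T_1P+XT_1(P-X)+\sum_{B\ne B'}P_BT_1P_{B'}.
\]
By (\ref{eq:bessel}) we get
$\|\mathcal D(T_1)\|_F^2\le C\Lambda^2(b+|\cQ|)$, and (\ref{eq:leak}) completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
We have $|v|_t\le2+2|v_\nu||\log t|$. Let $x=C_0\log(2+n/\eta^2)$, and apply
Lemma \ref{lem:main} with $\Lambda=2+2|v_\nu|x$ and $L=\max\{2,(N/J)^{1/d}\}$.
By Lemma \ref{lem:bumps}(d), the integral there is at most
\[
  Cn\eta^{-2}\int_{|\log t|>x}(1+|\log t|)^2\alpha(t)^2\,\frac{\dif t}{t}\le C
\]
if $C_0$ is large enough. The remaining term gives the stated bound.
\end{proof}

\subsection{The compressed estimating equations}

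From now on $\bth\in\Theta$, so $\eta$ is bounded above and below. We often use
the inequality $|v|_t\le2|v|_hw(t)$.

\begin{lemma} \label{lem:count}
For every shift and every $h>0$, with the sum taken over grid cubes,
\[
  \sum_{\ell(Q)\le1}w(\ell(Q))^4\min\{1,\snr(Q)\}\le CM_h,\qquad
  \int w(t)^4\,p\dif\mu\le CM_h.
\]
In particular, $N$ and the number of leaves for $\nu_0=\nu$ are at most $CM_h$.
\end{lemma}

\begin{proof}
A shifted cube is covered by $2^d$ standard cubes of the same side, so we may
use the standard grid. Every occupied unit cube is resolved. An occupied
unresolved cube of level $j$ therefore lies in an unresolved child of a resolved
cube of some level $i<j$. Hence
\[
  \sum_{\ell(Q)=2^{-j}}\min\{1,\snr(Q)\}\le
  m_j+2^d\sum_{i<j}2^{-2\nu(j-i-1)}m_i.
\]
Since $w(2^{-j})\le(1+|j-i|)w(2^{-i})$, the first bound follows. By Lemma
\ref{lem:bumps}(d), the integral of $p$ over $2^{-j-1}<t\le2^{-j}$ is at most
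$C$ times the left side of the last display. For $t>1$, we have
$p\le Ct^{-d-4}$, and $p$ vanishes outside a set of $u$ of volume $Cm_0t^d$.
This range contributes at most $Cm_0w(1)^4$ to the second bound. Finally, every
leaf is a child of a resolved grid cube.
\end{proof}

Let $\tilde f_\xi$ and $\tilde f_\xi^\circ$ be the cellwise interpolants of the
bumps. Define $\tilde F,\tilde G$ from them as we defined $F,G$, and put
$E=F-\tilde F$. Let $\be_i$ be the $i$th coordinate vector and $n_i$ the number
of sites in the cell of $\bx_i$. A real function $\zeta(t)$ acts on $\mathcal H$
by multiplying the first component and annihilating the second. With
$\hat F_r=F+E(\bD_r-\bI)$, we have $\tilde{\bV}=\tilde F^*\tilde F$ and
$\hat{\bV}=\hat F_1^*\hat F_2$.

\begin{lemma} \label{lem:interp}
If $\bx_i$ lies in a cell of side $\ell$, then
\[
  \int\max(t/\ell,\ell/t)^{\min(\nu_-,1)}
  \bigl\{(f_\xi-\tilde f_\xi)(\bx_i)^2+
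  (f^\circ_\xi-\tilde f^\circ_\xi)(\bx_i)^2\bigr\}\dif\mu\le C\ell^{2\nu}.
\]
\end{lemma}

\begin{proof}
Interpolation is bounded in the supremum norm and reproduces $\mathcal P$. Both
residuals are therefore at most $Ct^\nu\min\{1,(\ell/t)^q\}$. They vanish unless
$u$ is within $t$ of $\bx_i$ or of a node of its cell, which is a set of volume
at most $Ct^d$. Now integrate over $t$.
\end{proof}

\begin{lemma} \label{lem:trace}
Fix the partitions and a symmetric matrix $\bm S$, and let
$\delta=\max_in_i(\|E\be_i\|^2+\|\zeta E\be_i\|^2)$. Then
$\tr\{\bm S(\hat F_1^*\zeta\hat F_2-F^*\zeta F)\}$ has mean zero and variance at
most $C(\delta+\delta^2)\|\bm S\|_V^2$.
\end{lemma}

\begin{proof}
Let $\bm d_r$ be the diagonal of $\bD_r-\bI$. The vectors $\bm d_1,\bm d_2$ are
independent, with mean zero and covariance at most $\mathrm{diag}(n_i)$. The
trace equals
\[
  \sum_i(d_{1i}+d_{2i})\langle\zeta E\be_i,F\bm S\be_i\rangle
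  +\sum_{i,j}d_{1i}d_{2j}S_{ij}\langle\zeta E\be_i,E\be_j\rangle.
\]
Its variance is at most $2\delta\|F\bm S\|_F^2+\delta^2\|\bm S\|_F^2$. Since
$\bV\succeq\eta^2\bI$, both norms are at most $C\|\bm S\|_V$.
\end{proof}

\begin{proof}[Proof of claims 1--3 of Theorem \ref{thm:uee}]
Claim 1 holds because $\E(\hat{\bV}\mid U)=\bV$ and $\tilde{\bA}$ does not
involve $\bD_1$ or $\bD_2$.

For claim 2, record in each cell the two sampled sites and the sums of
$g(\bx_i)g'(\bx_i)$, $g(\bx_i)y_i$ and $y_i^2$, for $g,g'$ in a basis of
$\mathcal P$. Let $\mathcal S_B$ be the space of vectors on $B$ that agree on
each cell with a member of $\mathcal P$. Its dimension is at most
$q_0(2L)^d2^{kd}\le CL^C$. The contrasts on $B$ are the orthogonal sum of the
contrasts in $\mathcal S_B$ and the orthogonal complement of $\mathcal S_B$. The
$B\times B$ submatrices of $\tilde{\bS}$ and of its derivative have range in
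$\mathcal S_B$. So the block of $\tilde{\bA}$ is a matrix acting on
$\mathcal S_B$, plus $v_\eta\eta^{-2}$ times the projection onto the complement.
The rows and columns of the $B\times B$ submatrix of $\hat{\bS}$ lie in the span
of $\mathcal S_B$ and the coordinate vectors of the sampled sites, and this
submatrix involves $K$ only at nodes and sampled sites. All the inner products
needed are determined by the recorded numbers. Each block thus requires linear
algebra in dimension $CL^C$. The bound on the number of leaves follows from
(\ref{eq:mj}), which holds for the shifted grid up to a constant factor.

For claim 3, apply Lemma \ref{lem:main} with $\Lambda=L^{1/4}|v|_h$. By Lemma
\ref{lem:count}, $|\cQ|\le1+CM_h/L^d$, and the integral in Lemma \ref{lem:main}
is at most $\Lambda^{-2}\int|v|_t^4p\dif\mu\le CL^{-1/2}|v|_h^2M_h$. Hence
\[
  \E_U\|\bA-\bA_{\cQ}\|_V^2\le CL^{-1/2}(1+\log L)(M_h+L^d)|v|_h^2.
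\]

To compare $\bA_{\cQ}$ with $\tilde{\bA}$, fix a block and normalize
$\bW=\bW_B$ so that $\bW^T\bV\bW=\bI$. Then $\|\bW\|\le C$. Put
$\bm\Gamma=\bW^T\tilde{\bV}\bW$, $\bH=\bW^T\dot{\bV}\bW$ and
$\tilde{\bH}=\bW^T(\tilde F^*\tilde G+\tilde G^*\tilde F)\bW$. Every leaf has
$\snr<1$, so Lemma \ref{lem:interp} gives
\[
  \|E\bW\|_F^2\le C\sum_{i\in B}\|E\be_i\|^2\le C(2L)^d2^{-2\nu k}\le C/L.
\]
Thus $\|\bm\Gamma-\bI\|_F\le CL^{-1/2}\le1/2$ for large $L$. Using
$F^*G-\tilde F^*\tilde G=E^*G+\tilde F^*(G-\tilde G)$, we find that the block's
contribution to $\tilde{\bA}-\bA_{\cQ}$ has squared $V$-norm
\[
  \|\bm\Gamma^{-1}\tilde{\bH}\bm\Gamma^{-1}-\bH\|_F^2\le
  CL^{-1}\|G\bW\|^2+C\sum_{i\in B}\|(G-\tilde G)\be_i\|^2.
\]
Here $\|G\bW\|^2\le v_\eta^2+C\int|v|_t^2p_B\dif\mu$, and the sum of this over
the blocks is at most $CM_h|v|_h^2$. By Lemmas \ref{lem:interp} and
\ref{lem:count},
\[
  \sum_{i=1}^n\|(G-\tilde G)\be_i\|^2\le
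  C|v|_h^2(1+k)^22^{-2\nu k}\sum_{\text{leaves }Q}w(\ell(Q))^2\snr(Q)
  \le CL^{-1}M_h|v|_h^2.
\]
Adding the blocks by (\ref{eq:bessel}), we obtain
\begin{equation} \label{eq:Aerr}
  \E_U\|\tilde{\bA}-\bA\|_V^2\le CL^{-1/3}(M_h+L^d)|v|_h^2.
\end{equation}
Finally,
\[
  \E(\psi_v-s_v)^2=\tfrac12\E\|\tilde{\bA}-\bA\|_V^2
  +\tfrac14\E\bigl[\tr\{\tilde{\bA}(\hat{\bV}-\bV)\}\bigr]^2.
\]
Lemma \ref{lem:trace} applies to the last term with $\zeta=1$ and
$\delta\le CL^{-2d}$. Since
$\|\tilde{\bA}\|_V^2\le2\|\tilde{\bA}-\bA\|_V^2+4v^T\FI v$, claim 3 follows.
\end{proof}

\subsection{A lower bound on the information}

For the rest of the appendix the sites lie in $[0,1)^d$ and $v_\kappa=0$. The
next lemma finds informative contrasts at two different scales in any design.
They are what separates the smoothness from the scale.

\begin{lemma} \label{lem:families}
Fix $\epsilon\in(0,1]$, and let constants depend on $\epsilon$. Compute the
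$m_j$ with some smoothness $\nu_1\in[\nu_-,\nu_+]$, and suppose that
$\bar m=\max_j2^{-\epsilon j}m_j$ exceeds a large enough constant. Then for
$r=1,2$ there are a level $j_r$, with $\ell_r=2^{-j_r}$, and a family $\cA_r$ of
contrasts supported in disjoint standard dyadic cubes, such that
\begin{itemize}
\item[(a)] $2^{-\epsilon j_r}m_{j_r}\ge c\bar m$ and
$cm_{j_r}\le|\cA_r|\le m_{j_r}$;
\item[(b)] each $\ba\in\cA_r$ has $\sum_i|a_i|\le C$ and
$|\ba|^2\le\ell_r^{2\nu_1}$, and
$c\ell_r^{2\nu}\le\ba^T\bS\ba\le C\ell_r^{2\nu}$ throughout $\Theta$;
\item[(c)] throughout $\Theta$, the numbers
$\varrho_{\ba}=\partial_\nu\log\ba^T\bS\ba$ satisfy
$|\varrho_{\ba}-2\log\ell_r|\le C$ for $\ba\in\cA_r$, and
$\varrho_{\ba'}-\varrho_{\ba}\ge1$ for $\ba\in\cA_1$, $\ba'\in\cA_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an integer $k_0$ with $2^{-\epsilon k_0}2^d(q_0+1)\le1/2$. Call a level
$j\ge k_0$ \emph{good} if $m_{j-k_0}\le2^{-\epsilon k_0}m_j$. At a good level,
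with $\ell=2^{-j}$, group the resolved cubes by their ancestors at level
$j-k_0$. These ancestors are resolved, so the groups with fewer than
$2^d(q_0+1)$ members account for at most half of the cubes. At least
$2^{-k_0d-1}m_j$ groups remain. Each of them contains $q_0+1$ cubes whose
integer coordinates agree modulo $2$, and these are at distance at least $\ell$
from each other. Some combination of the averages over these cubes, with a
coefficient vector of unit length, annihilates $\mathcal P$. This defines one
contrast $\ba$ for each remaining group.

Clearly $\sum|a_i|\le C$, and $|\ba|^2\le\ell^{2\nu_1}$ because the cubes are
resolved. Apply Lemma \ref{lem:bumps}(b) to a smooth cutoff that equals one on
the cube with the largest absolute coefficient and vanishes on the others. This
gives $\ba^T\bS\ba\ge c\ell^{2\nu}$. In the other direction, the bounds on
$f_\xi$ and Taylor's theorem give
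\[
  \int(\ba^T\bff_\xi)^2\dif u\le Ct^{d+2\nu}\min\{1,(\ell/t)^{2q}\},
  \quad\text{so}\quad
  \int\{1+|\log(t/\ell)|\}(\ba^T\bff_\xi)^2\dif\mu\le C\ell^{2\nu}.
\]
Together with Lemma \ref{lem:bumps}(a), this proves (b) and a bound
$|\varrho_{\ba}-2\log\ell|\le C_1$ at every good level.

It remains to find two good levels. Choose an integer $k_1$ with
$2k_1\log2\ge2C_1+1$. Let $j_1$ maximize $2^{-\epsilon j}m_j$ over all $j$, and
let $j_2$ maximize it over $j\le j_1-k_1$. Since $m_{j-1}\ge2^{-d}m_j$, the
second maximum is at least $2^{-dk_1}\bar m$. Since $m_j\le2^{jd}$, a large
$\bar m$ forces $j_1\ge k_1$ and $j_2\ge k_0$. Both levels are good by
maximality, and the choice of $k_1$ gives the rest of (c).
\end{proof}

\begin{lemma} \label{lem:info}
In the setting of Lemma \ref{lem:families}, take $\nu_1=\nu$, $h=\ell_1$ and
$m'=\min(m_{j_1},m_{j_2})$. If $\bar m$ is large enough, then
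\[
  m'|v|_h^2\le C\,v^T\FI v,\qquad nv_\eta^2\le C(M_h/m')\,v^T\FI v.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:bessel} with $U=0$, selecting the root and the cubes that
support $\cA_r$. The unit vectors $g_{\ba}=F\ba/\|F\ba\|$ then satisfy
$\sum_{\cA_r}g_{\ba}g_{\ba}^*\preceq CP$. Hence
\[
  \sum_{\ba\in\cA_r}\Bigl(\frac{\ba^T\dot{\bV}\ba}{\ba^T\bV\ba}\Bigr)^2
  =\sum_{\ba\in\cA_r}\langle g_{\ba},F\bA F^*g_{\ba}\rangle^2
  \le C\|\bA\|_V^2=2C\,v^T\FI v.
\]
Now $\ba^T\dot{\bV}\ba=(v_\phi+v_\nu\varrho_{\ba})\ba^T\bS\ba+v_\eta\eta^2|\ba|^2$,
and $\ba^T\bS\ba\ge c\,\ba^T\bV\ba$ by Lemma \ref{lem:families}(b). By Lemma
\ref{lem:families}(c), for $\ba\in\cA_1$ and $\ba'\in\cA_2$,
\[
  |v|_h\le C\bigl(|v_\phi+v_\nu\varrho_{\ba}|+|v_\phi+v_\nu\varrho_{\ba'}|
  +|v_\eta|\bigr).
\]
Averaging the square over $\min_r|\cA_r|\ge cm'$ disjoint pairs gives
\begin{equation} \label{eq:info1}
  m'|v|_h^2\le C(v^T\FI v+m'v_\eta^2).
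\end{equation}
Resolved cubes have side at least $n^{-1/(2\nu)}$, so (\ref{eq:mj}) gives
$M_h\le Cn^{d/(2\nu+d)}\log^4n$. Since $n\ge\bar m$, the ratios $M_h/n$ and
$N/n$ are as small as we please. The information about $\log\eta^2$ is
$\frac12\tr\{(\bI-\bS\bV^{-1})^2\}\ge n/2-N\ge n/4$. The score in the direction
$(v_\phi,v_\nu,0,0)$ has variance at most
$C\int|v|_t^2p\dif\mu\le CM_h|v|_h^2$. By the triangle inequality,
\begin{equation} \label{eq:info2}
  nv_\eta^2\le C(v^T\FI v+M_h|v|_h^2).
\end{equation}
Substitute (\ref{eq:info2}) into (\ref{eq:info1}) and absorb the term in
$M_h/n$. This gives the first claim, and the second then follows from
(\ref{eq:info2}).
\end{proof}

\begin{proof}[Proof of claim 4 of Theorem \ref{thm:uee}]
The claim is trivial for bounded $L$, so we may assume that $L$ and $m_{j_*}$
are large. Take $\epsilon=1/(2C_*)$. Condition (\ref{eq:regular}) at $j=0$ gives
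$\bar m\ge2^{-\epsilon j_*}m_{j_*}\ge(m_{j_*}/C_*)^{1/2}$, so Lemmas
\ref{lem:families} and \ref{lem:info} apply. Lemma \ref{lem:families}(a) and
(\ref{eq:regular}) give
\[
  c\,2^{\epsilon(j_r-j_*)}\le m_{j_r}/m_{j_*}\le C_*2^{-2\epsilon|j_r-j_*|}.
\]
Hence $|j_r-j_*|\le C$, and $M_h+L^d\le Cm_{j_*}\le Cm'$. By claim 3 and Lemma
\ref{lem:info}, $\Var(\bm\psi-\bs)\preceq CL^{-1/3}\FI$. Differentiating claim 1
shows that $-\E\nabla\bm\psi=\Cov(\bm\psi,\bs)$. So $\FI-\mathcal G$ is the
residual covariance in the linear regression of $\bs$ on $\bm\psi$, which is at
most $\Var(\bs-\bm\psi)$.
\end{proof}

\subsection{The efficient estimator}

Assume (\ref{eq:growth}), and until the last step assume that the working value
of $\kappa$ is correct. Constants may now depend on $\gamma$. We write
$x\lesssim x'$ for $x\le C(\log n)^Cx'$.

\begin{lemma} \label{lem:pilot}
For some $c_0\in(0,\gamma/4)$ there is a function $\tilde{\bth}$ of the data,
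computable in $O(n)$ operations with $O(n^{1-c})$ covariance evaluations, that
takes values in a fixed set of at most $n^C$ points of the parameter box and
satisfies $\Pr(|\tilde{\bth}-\bth|\le n^{-c_0})\to1$.
\end{lemma}

\begin{proof}
Subtract from $\by$ its means over the standard dyadic cubes of side about
$n^{-1/(2d)}$, and let $\tilde\eta^2$ be the mean square of the residuals. The
noise alone would give $\eta^2+O_P(n^{-1/2})$. The signal alone would give
$O_P(n^{-c})$, because $K$ is H\"older continuous. By the triangle inequality,
$\tilde\eta^2=\eta^2+O_P(n^{-c})$.

Apply Lemma \ref{lem:families} with $\nu_1=\nu_+$ and
$\epsilon=\min(1,\gamma\nu_+)$. There are $O(\log n)$ levels with $m_j>0$, and
$2^{\epsilon j}\le n^{\gamma/2}$ at each of them. So $|\cA_r|\ge n^{\gamma/3}$
for large $n$. Let $\hat\tau_r$ be the average of
$(\ba^T\by)^2-\tilde\eta^2|\ba|^2$ over $\cA_r$, and let $\tau_r(\bth)$ be the
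average of $\ba^T\bS\ba$. By Lemmas \ref{lem:bessel} and
\ref{lem:families}(b), the vector $(\ba^T\by)_{\ba\in\cA_r}$ has covariance at
most $C\ell_r^{2\nu}\bI$. It follows that
$\hat\tau_r=\tau_r(\bth)\{1+O_P(n^{-c})\}$.

By Lemma \ref{lem:families}(c), $\log(\tau_2/\tau_1)$ is a function of $\nu$
alone with derivative at least one. Also $\log\tau_r-\log\phi$ is a function of
$\nu$ with derivative $O(\log n)$. The map
$(\log\phi,\nu)\mapsto(\log\tau_1,\log\tau_2)$ and its inverse therefore have
Lipschitz constants $O(\log n)$.

To evaluate $\tau_r$, replace $Z$ by its interpolant on dyadic cells of side
about $n^{-c'}\ell_r$, for a small $c'>0$. By Lemma \ref{lem:interp} and
$\sum|a_i|\le C$, the relative error is $O(n^{-c'\nu_-})$, uniformly in the
parameter. Using these values, minimize $\max_r|\log(\tau_r/\hat\tau_r)|$ over a
grid of mesh $n^{-c'}$ in $(\log\phi,\nu)$, and round $\log\tilde\eta^2$ to a
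grid of the same mesh. If some $\hat\tau_r\le0$, return any grid point. The
error of the result is $O_P(n^{-c})$, and we take $c_0$ smaller than both $c$
and $\gamma/4$.

All the cubes used have side at least $n^{-C}$. Sort the sites by the
interleaved binary digits of their coordinates, to that precision. The keys have
$O(\log n)$ bits, so table lookup and radix sort do this in $O(n)$ operations.
Each dyadic cube is now an interval of the list and can be found by binary
search. We list the resolved cubes from the top down, and there are
$O(n^{d/(2\nu_-+d)})$ of them by (\ref{eq:mj}). A bounded number of passes
through the data gives all the sums over cubes and cells. The remaining work is
$n^{d/(2\nu_-+d)+O(c')}$, which is $O(n^{1-c})$ for small $c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
\emph{Cost.} The shifted partitions are found by sorting, as in Lemma
\ref{lem:pilot}. By the proof of claim 2 of Theorem \ref{thm:uee}, computing
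$\hat{\FI}$ and all the iterations then takes
$O(n^{d/(2\nu_-+d)}L^C\log n)$ operations. Choose $c_1$ so small that this is
$O(n^{1-c})$ and $L^d\le n^\gamma$ for large $n$. This proves claim 1.

\emph{Size of the information.} Let $M=M_1$, evaluated at the true parameter,
and put
\[
  |v|_*^2=M(v_\phi^2+v_\nu^2)+nv_\eta^2.
\]
A cube that is resolved for $\nu_+$ is resolved for $\nu$, so
$n^\gamma\le M\lesssim\max_jm_j$, and $M\le n$ for large $n$. In Lemma
\ref{lem:info} we have $m'\ge c_\epsilon n^{-\epsilon/(2\nu)}\max_jm_j$,
$M_h\lesssim M$ and $|v|\lesssim|v|_h$. Since $\epsilon$ can be arbitrarily
small,
\begin{equation} \label{eq:lower}
  v^T\FI v\ge n^{-o(1)}|v|_*^2\qquad\text{uniformly in }v.
\end{equation}

\emph{Smoothness in the parameter.} Let $|\bth'-\bth|\le1/\log n$. By Lemma
\ref{lem:bumps}(a), each partial derivative of $\bS(\bth')$ of order at most two
has the form $F^*\zeta F$, where
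\begin{equation} \label{eq:zeta}
  |\zeta(t)|\le C(1+|\log t|)^2\max(t,1/t)^{2/\log n}.
\end{equation}
The same derivative of $\hat{\bS}(\bth')$ is $\hat F_1^*\zeta\hat F_2$. For
$|\log t|\le C_0\log n$ we have $|\zeta|\lesssim1$, and for large $C_0$ the
other values of $t$ contribute a matrix of norm at most $1/n$. Thus
$\pm F^*\zeta F\preceq C(\log n)^2\bS+n^{-1}\bI$. Recall that
$\pm\bm S\preceq\bm S'$ implies that the operator, Frobenius and nuclear norms
of $\bm S$ are at most those of $\bm S'$. Write
$[\bm S]=\bV^{-1/2}\bm S\bV^{-1/2}$, and note that
$\|[\bS]\|_F^2\le N\le CM$. Including the derivatives in $\log\eta^2$, we obtain
\begin{equation} \label{eq:smooth}
  \|[\partial_v\bV(\bth')]\|\lesssim|v|,\qquad
  \|[\partial_v\bV(\bth')]\|_F\lesssim|v|_*,\qquad
  \|[\partial_v\partial_{v'}\bV(\bth')]\|_F\lesssim|v|_*|v'|.
\end{equation}

\emph{Local asymptotic normality.} Let $v=\FI^{-1/2}u$. By (\ref{eq:lower}),
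$|v|_*\le n^{o(1)}$ and $|v|\le n^{-\gamma/2+o(1)}$. The matrix $[\dot{\bV}]$
has squared Frobenius norm $2|u|^2$ and operator norm tending to zero.
Diagonalizing it and applying Lindeberg's theorem gives
$s_v\Rightarrow\mathcal N(0,|u|^2)$. By (\ref{eq:smooth}), the matrix
$\bm S=[\bV(\bth+v)-\bV]$ satisfies $\|\bm S-[\dot{\bV}]\|_F\to0$. With
$\bm g=\bV^{-1/2}\by$, the log-likelihood ratio is
\[
  -\tfrac12\log|\bI+\bm S|+\tfrac12\bm g^T\{\bI-(\bI+\bm S)^{-1}\}\bm g
  =\tfrac12(\bm g^T\bm S\bm g-\tr\bm S)-\tfrac14\|\bm S\|_F^2+o_P(1).
\]
This equals $s_v-\frac12|u|^2+o_P(1)$, which proves claim 2.

\emph{Accuracy of $\bm\Psi$.} The bounds in this step and the next hold with
probability tending to one. By linearity it suffices to check them for the three
coordinate directions. Write $\bA_v$ for $\bA$, and let $\tilde{\bA}_v$ be the
matrix used by the algorithm.

A cube that is resolved for $\tilde\nu$ has side at least $n^{-1/(2\nu_-)}$, so
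it has $\snr\ge1/2$ for $\nu$. Lemma \ref{lem:count} then shows that $M_1$
evaluated at $\tilde{\bth}$ is at most $CM$. The shift is independent of
$\tilde{\bth}$, so we can apply (\ref{eq:Aerr}) at $\tilde{\bth}$, followed by
Markov's inequality. By (\ref{eq:smooth}),
$\|[\bV(\tilde{\bth})]-\bI\|\lesssim n^{-c_0}$ and
$\|\bA_v(\tilde{\bth})-\bA_v\|_V\lesssim n^{-c_0}|v|_*$. Together these give
\begin{equation} \label{eq:close}
  \|\tilde{\bA}_v-\bA_v\|_V\le n^{-c}|v|_*.
\end{equation}

For a fixed nonzero symmetric $\bm S$, the variable
$\{\by^T\bm S\by-\tr(\bm S\bV)\}/\|\bm S\|_V$ has an exponential tail with
universal constants. Given $U$, the matrix $\tilde{\bA}_v$ takes one of at most
$n^C$ fixed values. A union bound and (\ref{eq:close}) give
\begin{equation} \label{eq:quad}
  \bigl|\by^T(\tilde{\bA}_v-\bA_v)\by-\tr\{(\tilde{\bA}_v-\bA_v)\bV\}\bigr|
  \lesssim n^{-c}|v|_*.
\end{equation}

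Next let $R(\bth')=\tr\{\tilde{\bA}_v(\hat{\bV}-\bV)(\bth')\}$, which has the
form $\phi'R_0(\nu')$. Condition on $\by$ and $U$. All cells have side at least
$n^{-C}$, so Lemma \ref{lem:interp} shows that $\delta\lesssim L^{-2d}$ in Lemma
\ref{lem:trace} for every $\zeta$ satisfying (\ref{eq:zeta}). Hence $R_0$,
$R_0'$ and $R_0''$ have conditional second moments $\lesssim L^{-2d}|v|_*^2$ at
each $\nu'$ within $1/\log n$ of $\nu$. On that interval,
\[
  \sup(|R_0|+|R_0'|)\le|R_0(\nu)|+|R_0'(\nu)|+\int(|R_0'|+|R_0''|).
\]
By Markov's inequality,
\begin{equation} \label{eq:R}
  \sup_{|\bth'-\bth|\le1/\log n}\bigl\{|R(\bth')|+|\nabla R(\bth')|\bigr\}
  \le n^{-c}|v|_*.
\end{equation}

Let $\mathcal B$ be the box in the algorithm. It contains $\bth$ and has
diameter $O(n^{-c_0})$. Put $\bH(\bth')=-\nabla\bm\Psi(\bth')$. Then
\[
  2v^T\{\bH(\bth')-\FI\}v'=\partial_{v'}R(\bth')
  +\tr\{(\tilde{\bA}_v-\bA_v)\partial_{v'}\bV(\bth')\}
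  +\tr\bigl(\bA_v\{\partial_{v'}\bV(\bth')-\partial_{v'}\bV(\bth)\}\bigr).
\]
By (\ref{eq:smooth}), (\ref{eq:close}) and (\ref{eq:R}), this is at most
$n^{-c}|v|_*|v'|_*$ in absolute value on $\mathcal B$. Combining this with
(\ref{eq:lower}), and likewise combining (\ref{eq:quad}) and (\ref{eq:R}) with
(\ref{eq:lower}), we get
\begin{equation} \label{eq:final}
  \sup_{\bth'\in\mathcal B}\|\FI^{-1/2}\bH(\bth')\FI^{-1/2}-\bI\|\le n^{-c},
  \qquad |\FI^{-1/2}\{\bm\Psi(\bth)-\bs\}|\le n^{-c}.
\end{equation}
The first bound proves the statement about $\hat{\FI}$.

\emph{The iteration.} Let $\bth^\sharp=\bth+\hat{\FI}^{-1}\bm\Psi(\bth)$. By
(\ref{eq:final}), $\FI^{1/2}(\bth^\sharp-\bth)=\FI^{-1/2}\bs+o_P(1)$. By
(\ref{eq:lower}) and $c_0<\gamma/4$, we have $\bth^\sharp\in\mathcal B$. For
$\bth'\in\mathcal B$,
\[
  \bth'+\hat{\FI}^{-1}\bm\Psi(\bth')-\bth^\sharp
  =(\bI-\hat{\FI}^{-1}\bar{\bH})(\bth'-\bth),
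\]
where $\bar{\bH}$ is the average of $\bH$ over the segment from $\bth$ to
$\bth'$. Projection onto $\mathcal B$ does not increase the distance to
$\bth^\sharp$ in the $\hat{\FI}$-norm. If $\Delta_j$ is that distance for the
$j$th iterate, then
$\Delta_{j+1}\le Cn^{-c}\{\Delta_j+|\hat{\FI}^{1/2}(\bth^\sharp-\bth)|\}$ and
$\Delta_0\le n^C$. After $\lceil\log n\rceil$ steps the distance is $o_P(1)$.
This proves claim 3 when $\kappa$ is correct.

\emph{An incorrect range.} Let $d\le3$, and mark quantities under the true
range with a dagger. By \cite[Theorem 2]{zhang}, Mat\'ern laws on a bounded set
in these dimensions are equivalent when they share $\phi$ and $\nu$. The noise
and the auxiliary randomness are independent of $Z$. So every $o_P(1)$ statement
above also holds under the true law, and it remains to compare $(\bs,\FI)$ with
$(\bs^\dagger,\FI^\dagger)$.

The two spectral densities are comparable, so
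$c\bV\preceq\bV^\dagger\preceq C\bV$. Their difference, and its derivatives in
$\log\phi$ and $\nu$, are bounded by $C(\kappa^2+|\omega|^2)^{-\nu-d/2-7/8}$. By
the proof of Lemma \ref{lem:bumps}, the covariance matrix with this last
spectral density is a constant multiple of
$\int t^{7/4}\bff_\xi\bff_\xi^T\dif\mu$. The nuclear norms of
$[\bV^\dagger-\bV]$ and of $[\dot{\bV}^\dagger-\dot{\bV}]/|v|$ are therefore at
most
\[
  C\int t^{7/4}p\dif\mu\le C+C\sum_{j\ge0}2^{-7j/4}\min(2^{3j},M)
  \le CM^{5/12}.
\]
With the operator norm bound in (\ref{eq:smooth}), this gives
\[
  \|\bA_v^\dagger-\bA_v\|_V+|\tr\{\bA_v(\bV^\dagger-\bV)\}|\lesssim M^{5/12}|v|,
  \qquad
  \bigl|\|\bA_v\|_{V^\dagger}^2-\|\bA_v\|_V^2\bigr|\lesssim M^{5/12}|v|^2.
\]
By (\ref{eq:lower}), $M^{5/6}|v|^2\le n^{-c}v^T\FI v$. It follows that
$\E^\dagger(s_v^\dagger-s_v)^2=o(v^T\FI v)$ and
$v^T\FI^\dagger v=\{1+o(1)\}v^T\FI v$, uniformly in $v$. Claim 3 therefore holds
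with $(\bs^\dagger,\FI^\dagger)$. Claim 2 concerns only the true model and has
already been proved.
\end{proof}

\end{document}
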